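\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\E{\mathbb{E}}
\newcommand\F{\mathbf{F}}
\newcommand\R{\mathbf{R}}
\newcommand\Z{\mathbf{Z}}
\newcommand\Gr{{\operatorname{Gr}}}
\newcommand\Max{{\operatorname{Max}}}
\newcommand\eps{\varepsilon}

\begin{document}

\title{The sharp $k$-plane maximal estimate over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all $1 \leq k < d$ we prove the estimate for the $k$-plane Kakeya maximal function on $\F_q^d$ conjectured by Ellenberg, Oberlin and Tao, including the endpoint bound from $\ell^{d/k}$ to $L^d$. We also show that the operator norm at this endpoint is $2^{1-k/d}+o(1)$ in the limit $q \to \infty$, and that the same holds for the corresponding Nikodym maximal function. The proof combines an exact inequality for lines, obtained by the polynomial method, with a reduction from $k$-planes in dimension $d$ to lines in dimension $d-k+1$. This reduction is not specific to finite fields. It also gives the $k$-plane estimate over $\Z/N\Z$ up to a factor $N^\eps$, and it shows that the Euclidean Kakeya maximal conjecture implies its $k$-plane counterpart for every $k$.
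\end{abstract}

\maketitle

\section{Introduction}

Let $\F_q$ be the field with $q$ elements, and fix integers $1 \leq k < d$. Write $\Gr(d,k)$ for the set of $k$-dimensional subspaces $\omega$ of $\F_q^d$, equipped with the uniform probability measure. A translate $x+\omega$ will be called a \emph{$k$-plane with direction $\omega$}. The \emph{$k$-plane maximal function} of $f \colon \F_q^d \to [0,\infty)$ is
$$ f^*(\omega) \coloneqq \max_{x \in \F_q^d} \sum_{y \in x+\omega} f(y). $$
We study the estimates
\begin{equation}\label{lp-ls}
\|f^*\|_{L^s(\Gr(d,k))} \ll \|f\|_{\ell^p(\F_q^d)}
\end{equation}
that hold uniformly in $q$; see Section \ref{notation-sec} for our notation. Testing on $f=1$ and on the indicator function of one $k$-plane gives the necessary conditions
\begin{equation}\label{range}
1 \leq p \leq \frac{d}{k}, \qquad s \leq (d-k)p'.
\end{equation}
Ellenberg, Oberlin and Tao \cite[\S 4]{eot} conjectured that these conditions are also sufficient. The strongest case is the endpoint $(p,s)=(d/k,d)$. Accordingly, we define $\Max(d,k,q)$ to be the least constant for which
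\begin{equation}\label{max-def}
\E_{\omega \in \Gr(d,k)}\, f^*(\omega)^d \leq \Max(d,k,q) \Big( \sum_{x \in \F_q^d} f(x)^{d/k} \Big)^{k}
\end{equation}
for all $f$. The conjecture asserts that $\Max(d,k,q) \ll 1$.

This question contains the problem of finding the order of magnitude of the smallest Kakeya, Nikodym and Furstenberg sets. (See Tao \cite{tao} for a summary of bounds on Kakeya and Nikodym sets, and \cite{tao,hpvz} for recent constructions of the latter.) The earlier results closest to ours are as follows.
\begin{itemize}
\item For $k=1$, Dvir \cite{dvir} showed that Kakeya sets have cardinality $\gg q^d$, and Ellenberg, Oberlin and Tao \cite{eot} extended his method to obtain $\Max(d,1,q) \ll 1$. Dhar \cite{dhar} gave another proof with a nearly optimal constant.
\item Using multiplicities as in \cite{dkss}, Bukh and Chao \cite{bukh-chao} showed that every Kakeya set $K \subset \F_q^d$ obeys
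\begin{equation}\label{bc}
|K| \geq \frac{q^d}{(2-1/q)^{d-1}},
\end{equation}
which is asymptotically sharp. Nikodym sets obey the same lower bound up to an error $O(q^{d-1})$; see \cite[Appendix A]{tao}.
\item For general $k$, Ellenberg and Erman \cite{ee} showed that a set having at least $n$ points on a $k$-plane in \emph{every} direction has cardinality $\gg n^{d/k}$. Dhar, Dvir and Lund \cite{ddl} sharpened this to $2^{-d} n^{d/k}$. These results give \eqref{max-def} for indicator functions, with the average over $\omega$ replaced by the minimum. Some non-endpoint maximal estimates were obtained by Bueti \cite{bueti}.
\item The Euclidean form of the conjecture goes back to Drury \cite{drury2} and Christ \cite{christ}. Christ established it for $p \leq \frac{d+1}{k+1}$, and in full for $k \geq d/2$. Further bounds are due to Bourgain \cite{bourgain} and Oberlin \cite{oberlin}.
\end{itemize}

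Our main result, proved in Section \ref{main-sec}, confirms the conjecture for all $d$ and $k$ and determines the constant asymptotically.

\begin{theorem}[Sharp $k$-plane maximal estimate]\label{main}
Let $1 \leq k < d$. The estimate \eqref{lp-ls} holds throughout the range \eqref{range}. For every prime power $q$ one has
\begin{equation}\label{all-q}
\Max(d,k,q) \leq \left(2-\frac{1}{q}\right)^{k(d-k)},
\end{equation}
and in the limit $q \to \infty$ one has
\begin{equation}\label{asym}
\Max(d,k,q) = 2^{d-k}+o(1).
\end{equation}
\end{theorem}

For instance, suppose that $E \subset \F_q^d$ has at least $n$ points on a $k$-plane in each of a proportion $\lambda$ of the directions. Then
$$ |E| \geq \big(2^{-(d-k)/k}-o(1)\big)\, \lambda^{1/k} n^{d/k}. $$
Any subspace $E$ of dimension between $k$ and $d-1$ shows that the exponent of $\lambda$ is optimal. Applying \cite{ee} or \cite{ddl} to a union of random linear images of $E$ gives only $\lambda$ in place of $\lambda^{1/k}$.

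The constant in \eqref{asym} comes from the following inequality for lines, which we prove in Section \ref{poly-sec}. It contains \eqref{bc}, and it shows that the constant of Bukh and Chao is exactly the optimal one for the weighted problem, over every finite field.

\begin{theorem}[Exact inequality for lines]\label{lines}
Let $m \geq 1$. For every $f \colon \F_q^m \times \F_q \to [0,\infty)$ one has
\begin{equation}\label{line-ineq}
\E_{a \in \F_q^m} \max_{b \in \F_q^m} \Big( \sum_{t \in \F_q} f(b+ta,t) \Big)^{m+1} \leq \left(2-\frac1q\right)^m \sum_{x \in \F_q^{m+1}} f(x)^{m+1}.
\end{equation}
For all $m$ and $q$, equality holds for some non-zero $f$.
\end{theorem}

There is also a Nikodym version of Theorem \ref{main}. For a $(k-1)$-plane $\tau$ in $\F_q^d$, put
$$ f^{**}(\tau) \coloneqq \max_{\pi \supset \tau} \sum_{y \in \pi \backslash \tau} f(y), $$
where $\pi$ ranges over $k$-planes. When $k=1$, this is the maximum over the punctured lines through a point. In Appendix \ref{nik-app} we deduce

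\begin{theorem}[Sharp Nikodym maximal estimate]\label{nikodym}
The least constant $C$ for which $\E_\tau f^{**}(\tau)^d \leq C \|f\|_{\ell^{d/k}}^d$ holds for all $f$ is $2^{d-k}+o(1)$.
\end{theorem}

The passage from lines to $k$-planes uses only the inequalities of H\"older and Minkowski, so it applies in other settings. Over $\Z/N\Z$ we take $\Gr(d,k)$ to be the orbit of the standard rank $k$ submodule under $\mathrm{GL}_d(\Z/N\Z)$, and define $f^*$ as before.

\begin{theorem}[Integers modulo $N$]\label{mod-n}
For every $\eps>0$, $N \geq 2$ and $f \colon (\Z/N\Z)^d \to [0,\infty)$ one has $\|f^*\|_{L^d} \ll_\eps N^\eps \|f\|_{\ell^{d/k}}$.
\end{theorem}

Now let $\omega$ be a $k$-dimensional subspace of $\R^d$. For $0<\delta<1$, define the plate
$$ P_\delta(\omega) \coloneqq \{u+v : u \in \omega,\ v \in \omega^\perp,\ |u| \leq 1,\ |v| \leq \delta\}. $$
For $f \geq 0$, put $f^*_\delta(\omega) \coloneqq \sup_x \delta^{k-d} \int_{x+P_\delta(\omega)} f$, and let $\Max_\R(d,k,\delta)$ be the least constant with
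$$ \int f^*_\delta(\omega)^d\, d\omega \leq \Max_\R(d,k,\delta)\, \|f\|_{L^{d/k}}^d. $$
The \emph{$k$-plane maximal conjecture} states that $\Max_\R(d,k,\delta) \ll_\eps \delta^{-\eps}$; the case $k=1$ is the Kakeya maximal conjecture. The closely related \emph{Drury--Christ conjecture} concerns the transform $T_kf(\omega,x) \coloneqq \int_{x+\omega} f$, where $x \in \omega^\perp$. It states that
\begin{equation}\label{dc}
\|T_k f\|_{L^s_\omega L^r_x} \ll_p \|f\|_{L^p(\R^d)} \quad \text{if} \quad 1 < p < \frac dk, \quad s=(d-k)p', \quad \frac dp = k+\frac{d-k}{r}.
\end{equation}
We do not prove these Euclidean conjectures, but we reduce both of them to the case of lines.

\begin{theorem}[Lines control $k$-planes in Euclidean space]\label{euclid}
Let $1 \leq k<d$.
\begin{itemize}
\item[(i)] One has $\Max_\R(d,k,\delta) \ll \Max_\R(d-k+1,1,\delta)$. In particular, the Kakeya maximal conjecture in $\R^{d-k+1}$ implies the $k$-plane maximal conjecture in $\R^d$.
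\item[(ii)] If \eqref{dc} holds for lines in $\R^{d-k+1}$, then it holds for $k$-planes in $\R^d$.
\end{itemize}
\end{theorem}

Theorems \ref{mod-n} and \ref{euclid} are proved in Section \ref{other-sec}.

\subsection{Notation}\label{notation-sec}

Throughout, $m \coloneqq d-k$ is the codimension, and all real-valued functions to which we apply operators are non-negative. The letter $p$ always denotes a Lebesgue exponent, with dual exponent $p'$. The notations $U \ll V$ and $U=O(V)$ mean $|U| \leq CV$, where $C$ depends only on $d$ and on any parameters shown as subscripts. We write $o(1)$ for a quantity that tends to zero as $q \to \infty$ with $d$ fixed, uniformly in all the functions involved. The symbol $\E$ denotes a uniform average, and $\ell^p$ norms use counting measure. In a mixed norm such as $L^s_a L^r_b$, the rightmost norm is taken first. We write $x_+ \coloneqq \max(x,0)$.

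\section{The polynomial method}\label{poly-sec}

In this section we prove Theorem \ref{lines}. As in \cite{dhar}, we ask polynomials to vanish with multiplicities proportional to $f$. As in \cite{dvir,ee}, we then pass to their top-degree parts. The exact constant is obtained by counting these top-degree parts separately in each degree.

Recall that the Hasse derivatives of a polynomial $P$ are defined by $P(x+z) = \sum_\beta P^{(\beta)}(x) z^\beta$. We say that $P$ \emph{vanishes to order $\mu$} at $x$ if $P^{(\beta)}(x)=0$ whenever $|\beta|<\mu$. For an integer $\mu \geq 0$ and polynomials in $n$ variables, this is a system of $\binom{\mu+n-1}{n}$ linear conditions. Passing to $P^{(\beta)}$ lowers the order of vanishing by at most $|\beta|$, and restricting to a line does not lower it; see \cite[\S 2]{dkss}.

Let $\mu \colon \F_q^{m+1} \to \{0,1,2,\dots\}$, and set
$$ F(a) \coloneqq \max_{b \in \F_q^m} \sum_{t \in \F_q} \mu(b+ta,t). $$
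Let $I$ be the space of polynomials $P(y,t) \in \F_q[y_1,\dots,y_m,t]$ that vanish to order $\mu(x)$ at every $x \in \F_q^{m+1}$. Write $P_D$ for the homogeneous part of $P$ of degree $D$, and define
$$ J_D \coloneqq \{ P_D(y,1) : P \in I,\ \deg P \leq D \}. $$
Let $h(D)$ be the codimension of $J_D$ in the space of polynomials in $y$ of degree at most $D$. The space $J_D$ is isomorphic to $I_{\leq D}/I_{\leq D-1}$. Hence $h(0)+\dots+h(D)$ is the codimension of $I_{\leq D}$ in the space of polynomials in $(y,t)$ of degree at most $D$. Counting the conditions that define $I$, we obtain
\begin{equation}\label{h-upper}
\sum_{D \geq 0} h(D) \leq \sum_{x \in \F_q^{m+1}} \binom{\mu(x)+m}{m+1}.
\end{equation}

To bound $h(D)$ from below, we claim:
\begin{itemize}
\item[(i)] Every $G \in J_D$ vanishes to order $\frac{F(a)-D}{q-1}$ at every $a \in \F_q^m$.
\item[(ii)] If $R \geq 1$ is an integer with $R \leq D/q-m$, then the linear functionals $G \mapsto G^{(\beta)}(a)$, with $a \in \F_q^m$ and $|\beta|<R$, are linearly independent on the polynomials of degree at most $D$.
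\end{itemize}

For (i), write $G = P_D(\cdot,1)$ with $P \in I$ and $\deg P \leq D$, and let $b$ attain the maximum defining $F(a)$. Suppose that $(q-1)|\beta| < F(a)-D$. We must show that $G^{(\beta)}(a)=0$, and we may assume $|\beta| \leq D$. The univariate polynomial
$$ t \mapsto P^{(\beta,0)}(b+ta,t) $$
has degree at most $D-|\beta|$. Counted with multiplicity, it has at least $F(a)-q|\beta| > D-|\beta|$ zeros, so it is the zero polynomial. Its coefficient of $t^{D-|\beta|}$ is $G^{(\beta)}(a)$, which proves (i).

For (ii), the Chinese remainder theorem supplies a polynomial on which these functionals take any prescribed values. Expand it in the basis
$$ \prod_{i=1}^m y_i^{\alpha_i} (y_i^q-y_i)^{\gamma_i}, \qquad 0 \leq \alpha_i < q, \quad \gamma_i \geq 0. $$
The terms with $|\gamma| \geq R$ vanish to order $R$ on all of $\F_q^m$, so they may be discarded. The remaining terms have degree at most $m(q-1)+q(R-1) \leq D$. This proves (ii).

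Now put
$$ r_D(a) \coloneqq \left\lfloor \min\left( \frac Dq - m, \frac{F(a)-D}{q-1} \right) \right\rfloor_+ . $$
By (i), the elements of $J_D$ vanish to order $r_D(a)$ at each $a$. By (ii), these conditions are independent. Therefore
\begin{equation}\label{h-lower}
h(D) \geq \sum_{a \in \F_q^m} \binom{r_D(a)+m-1}{m} \geq \frac{1}{m!} \sum_{a \in \F_q^m} r_D(a)^m.
\end{equation}

Given $f$, apply this with $\mu = \lceil Mf \rceil$ for a large parameter $M$. Then $F(a)/M$ converges to
$$ \Phi(a) \coloneqq \max_b \sum_t f(b+ta,t) $$
as $M \to \infty$. We combine \eqref{h-upper} and \eqref{h-lower}, divide by $M^{m+1}$, and let $M \to \infty$ with $q$ fixed. The sum over $D$ is a Riemann sum in $z=D/M$, and we get
$$ \frac{1}{m!} \sum_a \int_0^{\Phi(a)} \min\left(\frac zq, \frac{\Phi(a)-z}{q-1}\right)^m dz \leq \frac{1}{(m+1)!} \sum_x f(x)^{m+1}. $$
The minimum is a tent function with base $[0,\Phi(a)]$ and height $\Phi(a)/(2q-1)$. The integral thus equals $\frac{\Phi(a)^{m+1}}{(m+1)(2q-1)^m}$, and so
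$$ \sum_a \Phi(a)^{m+1} \leq (2q-1)^m \sum_x f(x)^{m+1}. $$
Dividing by $q^m$ gives \eqref{line-ineq}.

For the case of equality, let $f(0,0)=q$, let $f(y,t)=1$ whenever $t \neq 0$, and let $f$ vanish elsewhere. Then $\Phi(a) = 2q-1$ for all $a$, while $\sum_x f(x)^{m+1} = q^m(2q-1)$. Both sides of \eqref{line-ineq} equal $(2q-1)^{m+1}$. This completes the proof of Theorem \ref{lines}.

\section{Proof of the $k$-plane estimate}\label{main-sec}

We now prove Theorem \ref{main}. The argument has five steps.
\begin{enumerate}
\item We restrict to $k$-planes that are graphs $y = b+t_1a_1+\dots+t_ka_k$. Summation over such a graph is a composition of $k$ line transforms, each acting in $m+1$ dimensions.
\item We convert estimates for the line transform into anisotropic estimates, in which $y$ and $t$ carry different exponents; see Lemma \ref{aniso}.
\item We compose the anisotropic estimates. This bounds the constant for $k$-planes by a product of $k$ constants for lines; see Proposition \ref{product}.
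\item Only one factor in this product is a Kakeya maximal constant. The others are controlled by an inequality of Drury, whose constant we show to be at most $1+o(1)$; see Proposition \ref{drury}.
\item We insert Theorem \ref{lines} and give a matching example.
\end{enumerate}
Recursions from lines to $k$-planes were used by Bourgain \cite{bourgain} and Oberlin \cite{oberlin}. Norms of the type used in Step 2 also occur in the Strichartz estimates for the kinetic transport equation \cite{cp}. Their role here is to keep the \emph{same} exponent in every slope $a_j$, which is what produces the full $L^d$ norm on the Grassmannian.

\subsection{Step 1: Reduction to graphs}

It will be convenient to work in a setting that also covers Section \ref{other-sec}. Let $Y$ be either a finite abelian group with counting measure, or $\R^m$ with Lebesgue measure. Let $A$ and $T$ be $\sigma$-finite measure spaces, and let $(\nu_{a,t})_{a \in A, t \in T}$ be a measurable family of probability measures on $Y$. For a function $f$ on $Y \times T^k$, and for $a = (a_1,\dots,a_k) \in A^k$ and $b \in Y$, define
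$$ X_k f(a,b) \coloneqq \int_{T^k} \int_{Y^k} f(b+z_1+\dots+z_k,t)\, d\nu_{a_1,t_1}(z_1) \cdots d\nu_{a_k,t_k}(z_k)\, dt. $$
For an integer $j \geq 0$ and a real number $s \geq m+j$, define exponents by
\begin{equation}\label{exponents}
\frac{1}{r_j(s)} \coloneqq 1-\frac{m+j}{s}, \qquad p(s) \coloneqq r_0(s).
\end{equation}
For $s \geq m+k$, let $C_k(s) \in [0,\infty]$ be the least constant for which
\begin{equation}\label{ck-def}
\|X_k f\|_{L^s_a L^{r_k(s)}_b}^s \leq C_k(s)\, \|f\|_{L^{p(s)}(Y \times T^k)}^s
\end{equation}
for all $f$. Note that $s = m\,p(s)'$, that $p(d) = d/k$, and that $r_k(d) = \infty$.

In the \emph{finite field case} we take $Y = \F_q^m$ and $T=\F_q$ with counting measure, $A = \F_q^m$ with the uniform probability measure, and $\nu_{a,t}$ the point mass at $ta$. Then $X_kf(a,b)$ is the sum of $f$ over the $k$-plane $(b,0)+\omega_a$, where
$$ \omega_a \coloneqq \{ (t_1a_1+\dots+t_ka_k,t) : t \in \F_q^k \}. $$
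Every $k$-plane with direction $\omega_a$ has this form. Hence $f^*(\omega_a) \leq \|X_kf(a,\cdot)\|_{\ell^r}$ for every $r$, and so
$$ \E_a f^*(\omega_a)^s \leq C_k(s) \|f\|_{\ell^{p(s)}}^s. $$
Apply this to $f \circ g$ and average over $g \in \mathrm{GL}_d(\F_q)$. We have $(f \circ g)^*(\omega_a) = f^*(g\omega_a)$, and $g\omega_a$ is uniformly distributed in $\Gr(d,k)$. It follows that
\begin{equation}\label{graphs}
\E_{\omega \in \Gr(d,k)} f^*(\omega)^s \leq C_k(s) \|f\|_{\ell^{p(s)}}^s \qquad (s \geq d).
\end{equation}

\subsection{Step 2: Anisotropic estimates for lines}

We return to the general setting.

\begin{lemma}[Changing exponents]\label{aniso}
\leavevmode
\begin{itemize}
\item[(i)] If $s \geq \sigma \geq m+1$, then $C_1(s) \leq C_1(\sigma)$.
\item[(ii)] If $j \geq 1$ and $s \geq m+j$, then every function $g$ on $Y \times T$ obeys
$$ \|X_1 g\|^s_{L^s_a L^{r_j(s)}_b} \leq C_1(s-j+1)\, \|g\|^s_{L^{p(s)}_t L^{r_{j-1}(s)}_y}. $$
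\end{itemize}
\end{lemma}

\begin{proof}
For $s \geq \sigma \geq m+1$ and $\theta \coloneqq \sigma/s$, the definition \eqref{exponents} gives
\begin{equation}\label{theta}
\frac{\theta}{p(\sigma)} + 1-\theta = \frac{1}{p(s)}, \qquad \frac{\theta}{r_1(\sigma)}+1-\theta = \frac{1}{r_1(s)}.
\end{equation}

For (i), normalize $\|g\|_{p(s)}=1$, and set $G \coloneqq g^{p(s)}$ and $h \coloneqq G^{1/p(\sigma)}$. Then $\|h\|_{p(\sigma)}=1$, and $g = h^\theta G^{1-\theta}$ by \eqref{theta}. H\"older's inequality gives $X_1 g \leq (X_1 h)^\theta (X_1 G)^{1-\theta}$. By translation invariance, $\int_Y X_1G(a,b)\,db = 1$ for every $a$. So H\"older's inequality in $b$, together with \eqref{theta}, gives
$$ \|X_1g(a,\cdot)\|_{r_1(s)}^s \leq \|X_1 h(a,\cdot)\|_{r_1(\sigma)}^{\sigma}. $$
Integrating in $a$ proves (i).

For (ii), put $\sigma \coloneqq s-j+1$. In addition to \eqref{theta}, we now have
\begin{equation}\label{theta2}
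\frac{\theta}{p(\sigma)} = \frac{\sigma-m}{s} = \frac{1}{r_{j-1}(s)}, \qquad \frac{\theta}{r_1(\sigma)} = \frac{\sigma-m-1}{s} = \frac{1}{r_j(s)}.
\end{equation}
Normalize the mixed norm of $g$ to be $1$, and set $u(t) \coloneqq \|g(\cdot,t)\|_{r_{j-1}(s)}^{p(s)}$, so that $\int_T u = 1$. Since $r_{j-1}(s)$ is finite, we can write
$$ g(y,t) = u(t)^{1/p(s)}\, w(y,t)^{1/r_{j-1}(s)} $$
with $\int_Y w(y,t)\,dy = 1$ for almost every $t$. Let $h \coloneqq (uw)^{1/p(\sigma)}$. Then $\|h\|_{p(\sigma)}=1$, and $g = h^\theta u^{1-\theta}$ by \eqref{theta} and \eqref{theta2}. As $u$ does not depend on $y$, we have $X_1u = 1$ everywhere. H\"older's inequality therefore gives $X_1 g \leq (X_1h)^\theta$. Using \eqref{theta2} once more,
$$ \|X_1g\|^s_{L^s_aL^{r_j(s)}_b} \leq \|(X_1h)^\theta\|^s_{L^s_aL^{r_j(s)}_b} = \|X_1h\|^\sigma_{L^\sigma_a L^{r_1(\sigma)}_b} \leq C_1(\sigma), $$
as required.
\end{proof}

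\subsection{Step 3: Iteration}

\begin{proposition}[Product inequality]\label{product}
For all $s \geq m+k$ one has
$$ C_k(s) \leq C_1(s)\, C_1(s-1) \cdots C_1(s-k+1). $$
In particular,
\begin{equation}\label{two-bounds}
C_k(s) \leq C_1(s-k+1)^k \qquad \text{and} \qquad C_k(d) \leq C_1(m+1)\, C_1(m+2)^{k-1}.
\end{equation}
\end{proposition}

\begin{proof}
Write $p = p(s)$ and $r_j = r_j(s)$. Since $s-m \geq 1$, we have $p = s/(s-m) \leq s$. We use the abbreviations $a_{\leq j} = (a_1,\dots,a_j)$, $t_{>j} = (t_{j+1},\dots,t_k)$, and so on. Let $f_0 \coloneqq f$, and for $1 \leq j \leq k$ let
$$ f_j(a_{\leq j},y,t_{>j}) \coloneqq \int_T \int_Y f_{j-1}(a_{<j},y+z,t_j,t_{>j})\, d\nu_{a_j,t_j}(z)\, dt_j. $$
Thus $f_j$ is obtained by applying $X_1$ to $f_{j-1}$ in the variables $(y,t_j)$, and $f_k = X_kf$. Set
$$ N_j \coloneqq \|f_j\|^s_{L^s_{a_{\leq j}} L^p_{t_{>j}} L^{r_j}_y}. $$
Then $N_0 = \|f\|_p^s$, because $r_0=p$, and $N_k$ is the left-hand side of \eqref{ck-def}.

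Fix $a_{<j}$. Since $p \leq s$, Minkowski's inequality lets us move the norm in $a_j$ inside the norm in $t_{>j}$. We may then apply Lemma \ref{aniso}(ii) for each fixed $t_{>j}$. This gives
\begin{align*}
\|f_j\|_{L^s_{a_j} L^p_{t_{>j}} L^{r_j}_y} &\leq \|f_j\|_{L^p_{t_{>j}} L^s_{a_j} L^{r_j}_y} \\
&\leq C_1(s-j+1)^{1/s}\, \|f_{j-1}\|_{L^p_{t_{>j}} L^p_{t_j} L^{r_{j-1}}_y}.
\end{align*}
Raising to the power $s$ and integrating in $a_{<j}$, we obtain $N_j \leq C_1(s-j+1) N_{j-1}$. The first claim follows by taking $j=1,\dots,k$ in turn. The bounds \eqref{two-bounds} then follow from Lemma \ref{aniso}(i).
\end{proof}

\subsection{Step 4: The constant in Drury's inequality}

The exponent $s=m+2$ corresponds to the X-ray estimate of Drury \cite{drury} and Christ \cite{christ}; for finite field versions see \cite{csw}. We follow Drury's method of expanding an integer power, and keep track of the constant.

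\begin{proposition}[Drury's inequality with constant one]\label{drury}
In the finite field case, $C_1(m+2) \leq 1+o(1)$.
\end{proposition}

\begin{proof}
Put $n \coloneqq m+2$ and $p \coloneqq p(n) = n/2$, and note that $r_1(n)=n$. Normalize $\|f\|_{\ell^p}=1$ and let $v_t \coloneqq \|f(\cdot,t)\|_{\ell^p}$. Then
\begin{equation}\label{v-bounds}
\sum_t v_t^p = 1, \qquad V \coloneqq \sum_t v_t \leq q^{1-1/p} = q^{m/n}.
\end{equation}
The quantity to be bounded is
\begin{equation}\label{expand}
\E_a \sum_b X_1f(a,b)^n = q^{-m} \sum_{t_1,\dots,t_n \in \F_q}\ \sum_{a,b} \prod_{i=1}^n f(b+t_ia,t_i).
\end{equation}

Fix a tuple $(t_1,\dots,t_n)$ with every $v_{t_i}$ non-zero, as the other tuples contribute nothing. Let $\theta_t$ be the number of occurrences of $t$ in the tuple, divided by $p$, so that $\sum_t \theta_t = 2$. We claim that
\begin{equation}\label{finner}
\sum_{a,b} \prod_{i=1}^n f(b+t_ia,t_i) \leq q^{m(\max_t \theta_t-1)_+} \prod_{i=1}^n v_{t_i}.
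\end{equation}
For each $t$ in the tuple, put $g_t(a,b) \coloneqq (f(b+ta,t)/v_t)^p$. We need to bound $\sum_{a,b} \prod_t g_t^{\theta_t}$. For $t \neq t'$, the map $(a,b) \mapsto (b+ta,b+t'a)$ is a bijection, so $\sum_{a,b} g_tg_{t'} = 1$. Also $\sum_{a,b} g_t^2 \leq q^m$.

If every $\theta_t$ is at most $1$, then $(\theta_t)$ is a convex combination of indicator vectors of two-element sets. H\"older's inequality then gives $\sum_{a,b} \prod_t g_t^{\theta_t} \leq 1$. If instead $\theta_{t_*}>1$ for some $t_*$, we write
$$ \prod_t g_t^{\theta_t} = (g_{t_*}^2)^{\theta_{t_*}-1} \prod_{t \neq t_*} (g_tg_{t_*})^{\theta_t}. $$
The exponents on the right sum to $1$, so H\"older's inequality gives the bound $q^{m(\theta_{t_*}-1)}$. This proves \eqref{finner}.

We now split the tuples in \eqref{expand} into three classes.
\begin{itemize}
\item The tuples in which no value occurs more than $p$ times contribute at most $q^{-m}V^n$.
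\item The constant tuples contribute at most $\sum_t v_t^n$.
\item For $1 \leq j<p$, the tuples in which some value occurs exactly $n-j$ times contribute at most
$$ \binom nj q^{-mj/p}\, V^j \sum_t v_t^{n-j} \leq \binom nj q^{-mj/n} = o(1), $$
by \eqref{v-bounds} and the inequality $n-j>p$.
\end{itemize}
It remains to show that $q^{-m}V^n + \sum_t v_t^n \leq 1+o(1)$. Let $B$ be the set of $t$ with $v_t^p \geq q^{-1/2}$, so that $|B| \leq q^{1/2}$, and let $\eta \coloneqq \sum_{t \in B} v_t^p$. Applying H\"older's inequality separately on $B$ and on its complement gives
$$ V \leq q^{m/(2n)} + q^{m/n}(1-\eta)^{1/p}, $$
whence $q^{-m}V^n \leq (1-\eta)^2+o(1)$. On the other hand,
$$ \sum_t v_t^n = \sum_t (v_t^p)^2 \leq \eta^2+q^{-1/2}. $$
Since $(1-\eta)^2+\eta^2 \leq 1$, the proposition follows.
\end{proof}

\subsection{Step 5: Conclusion of the proof}

Theorem \ref{lines} says that $C_1(m+1) = (2-1/q)^m$ in the finite field case. By \eqref{two-bounds} and Lemma \ref{aniso}(i),
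\begin{equation}\label{ck-bound}
C_k(s) \leq (2-1/q)^{km} \qquad \text{for all } s \geq d.
\end{equation}
Taking $s=d$ in \eqref{graphs} gives \eqref{all-q}. More generally, for $1<p \leq d/k$ we may take $s = mp' \geq d$, for which $p(s)=p$. This proves \eqref{lp-ls} for this $s$, and hence for all smaller $s$. The case $p=1$ is trivial.

From \eqref{graphs}, \eqref{two-bounds} and Proposition \ref{drury} we also have
$$ \Max(d,k,q) \leq (2-1/q)^m (1+o(1))^{k-1} = 2^{d-k}+o(1). $$
For the reverse inequality, consider
\begin{equation}\label{example}
f \coloneqq 1+q^k 1_{\{0\}}.
\end{equation}
Then $f^*(\omega) = 2q^k$ for every $\omega$, while $\sum_x f(x)^{d/k} = (2+o(1))q^d$. Substituting into \eqref{max-def} gives $\Max(d,k,q) \geq 2^{d-k}-o(1)$. This proves \eqref{asym} and completes the proof of Theorem \ref{main}.

\begin{remark}
The exponents $p=p(s)$ and $r=r_k(s)$ satisfy $d/p = k+m/r$. If we keep the $\ell^r$ norm over parallel planes in Step 1, instead of passing to the maximum, then \eqref{ck-bound} gives the finite field analogue of the mixed norm estimate \eqref{dc}, with the endpoint $p=d/k$ included.
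\end{remark}

\section{Other ambient spaces}\label{other-sec}

\subsection{Integers modulo $N$}

We use the Kakeya maximal theorem of Dhar \cite{dhar}: for all $n$ and $\eps>0$, the maximal function over lines in $(\Z/N\Z)^n$ obeys
$$ \E_\omega f^*(\omega)^n \ll_{n,\eps} N^\eps \sum_x f(x)^n. $$
Choose $Y$, $T$, $A$ and $\nu_{a,t}$ as in the finite field case, with $\Z/N\Z$ in place of $\F_q$. Among all directions of lines in $(\Z/N\Z)^{m+1}$, the proportion spanned by a vector of the form $(a,1)$ is
$$ \prod_{\ell \mid N,\ \ell \text{ prime}} (1+\ell^{-1}+\dots+\ell^{-m})^{-1} \gg_\eps N^{-\eps}. $$
Dhar's theorem with $n=m+1$ therefore gives $C_1(m+1) \ll_\eps N^\eps$ for every $\eps>0$. By \eqref{two-bounds}, the same bound holds for $C_k(d)$. The derivation of \eqref{graphs} is unchanged over $\Z/N\Z$, and Theorem \ref{mod-n} follows.

\subsection{Euclidean space}

We now prove Theorem \ref{euclid}. Take $Y=\R^m$, let $A$ be the unit ball of $\R^m$ with Lebesgue measure, and define $\omega_a \subset \R^m \times \R^k$ for $a \in A^k$ as before. The map $a \mapsto \omega_a$ is a chart of the Grassmannian whose Jacobian is comparable to $1$, and $O(1)$ rotations of its image cover the Grassmannian. It is therefore enough to treat the directions $\omega_a$.

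We begin with (ii). Take $T=\R$, and let $\nu_{a,t}$ be the point mass at $ta$. Let $x$ be the orthogonal projection of $(b,0)$ to $\omega_a^\perp$. Then $X_kf(a,b)$ is comparable to $T_kf(\omega_a,x)$, and the map $b \mapsto x$ has Jacobian comparable to $1$. The range $1<p<d/k$ corresponds to $d<s<\infty$. Hence \eqref{dc} is equivalent to the finiteness of $C_k(s)$ for all $s>m+k$. In the same way, the hypothesis of (ii) says that $C_1(s)$ is finite for all $s>m+1$. The claim now follows from \eqref{two-bounds}.

For (i), take $T = [-2,2]$, and let $\nu_{a,t}$ be the uniform probability measure on the ball of radius $\delta$ about $ta$. Then $X_1g(a,b)$ is a constant multiple of the average of $g$ over a tube that can be covered by $O(1)$ translates of $P_\delta(\omega_a)$. Therefore
$$ C_1(m+1) \ll \Max_\R(m+1,1,\delta). $$
By \cite[Theorem A]{christ}, the X-ray transform on $\R^{m+1}$ is bounded from $L^{(m+2)/2}$ to $L^{m+2}$ of the space of lines. Convolution in $y$ with a probability measure does not increase $L^p$ norms, so $C_1(m+2) \ll 1$ uniformly in $\delta$. From \eqref{two-bounds} we conclude that
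\begin{equation}\label{ck-euclid}
C_k(d) \ll \Max_\R(m+1,1,\delta).
\end{equation}

It remains to compare $X_k$ with $f^*_\delta$. For $n \in \Z^k$, let $f_n$ be the restriction of $(y,t) \mapsto f(y,t+n)$ to $\R^m \times T^k$. A translate of $P_\delta(\omega_a)$ lies in a ball of radius $\sqrt2$, hence in $\R^m \times (n+T^k)$ for some $n$. Within this region it is covered by $O(1)$ sets of the form
$$ \{ (y,t+n) : t \in T^k,\ |y-b-t_1a_1-\dots-t_ka_k| \leq \delta/2 \}. $$
The $k$-fold convolution of the uniform probability measure on the $\delta$-ball has density $\gg \delta^{-m}$ on the $\delta/2$-ball. Consequently
$$ f^*_\delta(\omega_a) \ll \sup_n \sup_b X_kf_n(a,b). $$
The functions $X_kf_n(a,\cdot)$ are continuous, so the suprema in $b$ are also essential suprema. Since $d \geq d/k$ and the cubes $n+T^k$ have bounded overlap, we obtain
$$ \int_{A^k} f^*_\delta(\omega_a)^d\, da \ll C_k(d) \sum_n \|f_n\|_{d/k}^d \ll C_k(d)\, \|f\|_{d/k}^d. $$
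Together with \eqref{ck-euclid}, this proves (i).

\appendix

\section{From Kakeya to Nikodym estimates}\label{nik-app}

Here we prove Theorem \ref{nikodym}. The argument is a weighted form of the standard projective one, which can be found in \cite[Appendix A]{tao}.

Embed $\F_q^d$ in $d$-dimensional projective space and extend $f$ by zero. Define $f^{**}(\tau)$ for every projective $(k-1)$-plane $\tau$ by the same formula as before, and let $\pi_\tau$ be a projective $k$-plane attaining the maximum. The $(k-1)$-planes of $\F_q^d$ account for a proportion $1-o(1)$ of the projective ones, and the two definitions agree on them. So it suffices to bound the average over projective $\tau$.

The complement of a projective hyperplane $H$ is an affine space of dimension $d$. The directions of its $k$-planes are the projective $(k-1)$-planes $\tau \subset H$. The $k$-planes with direction $\tau$ are the sets $\pi \backslash \tau$ with $\tau \subset \pi \not\subset H$. Applying \eqref{max-def} in this affine space gives
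$$ \E_{\tau \subset H}\, 1_{\pi_\tau \not\subset H}\, f^{**}(\tau)^d \leq \Max(d,k,q)\, \|f\|_{\ell^{d/k}}^d. $$
Now average over $H$. Then $\tau$ is uniformly distributed, and given $\tau$, the hyperplane $H$ is uniform among those containing $\tau$. The conditional probability that $H$ contains $\pi_\tau$ is
$$ \frac{q^m-1}{q^{m+1}-1} < \frac1q. $$
Hence
$$ \left(1-\frac1q\right) \E_\tau f^{**}(\tau)^d \leq \Max(d,k,q)\, \|f\|_{\ell^{d/k}}^d, $$
and the upper bound in Theorem \ref{nikodym} follows from \eqref{asym}.

For the lower bound, take $f$ as in \eqref{example}. A proportion $1-o(1)$ of the $(k-1)$-planes $\tau$ of $\F_q^d$ avoid the origin. For each of these, the $k$-plane spanned by $\tau$ and the origin gives $f^{**}(\tau) = 2q^k-q^{k-1}$. The least admissible constant is therefore at least $2^{d-k}-o(1)$, as claimed.

\begin{thebibliography}{99}

\bibitem{bourgain}
J. Bourgain, \emph{Besicovitch type maximal operators and applications to Fourier analysis}, Geom. Funct. Anal. \textbf{1} (1991), 147--187.

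\bibitem{bueti}
J. Bueti, \emph{An incidence bound for $k$-planes in $F^n$ and a planar variant of the Kakeya maximal function}, preprint (2006).

\bibitem{bukh-chao}
B. Bukh, T.-W. Chao, \emph{Sharp density bounds on the finite field Kakeya problem}, Discrete Anal. (2021), Paper No. 26.

\bibitem{csw}
A. Carbery, B. Stones, J. Wright, \emph{Averages in vector spaces over finite fields}, Math. Proc. Cambridge Philos. Soc. \textbf{144} (2008), 13--27.

\bibitem{cp}
F. Castella, B. Perthame, \emph{Estimations de Strichartz pour les \'equations de transport cin\'etique}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{322} (1996), 535--540.

\bibitem{christ}
M. Christ, \emph{Estimates for the $k$-plane transform}, Indiana Univ. Math. J. \textbf{33} (1984), 891--910.

\bibitem{dhar}
M. Dhar, \emph{Maximal and $(m,\epsilon)$-Kakeya bounds over $\mathbb{Z}/N\mathbb{Z}$ for general $N$}, arXiv:2209.11443.

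\bibitem{ddl}
M. Dhar, Z. Dvir, B. Lund, \emph{Simple proofs for Furstenberg sets over finite fields}, Discrete Anal. (2021), Paper No. 22.

\bibitem{drury}
S. W. Drury, \emph{$L^p$ estimates for the X-ray transform}, Illinois J. Math. \textbf{27} (1983), 125--129.

\bibitem{drury2}
S. W. Drury, \emph{Generalizations of Riesz potentials and $L^p$ estimates for certain $k$-plane transforms}, Illinois J. Math. \textbf{28} (1984), 495--512.

\bibitem{dvir}
Z. Dvir, \emph{On the size of Kakeya sets in finite fields}, J. Amer. Math. Soc. \textbf{22} (2009), 1093--1097.

\bibitem{dkss}
Z. Dvir, S. Kopparty, S. Saraf, M. Sudan, \emph{Extensions to the method of multiplicities, with applications to Kakeya sets and mergers}, SIAM J. Comput. \textbf{42} (2013), 2305--2328.

\bibitem{ee}
J. Ellenberg, D. Erman, \emph{Furstenberg sets and Furstenberg schemes over finite fields}, Algebra Number Theory \textbf{10} (2016), 1415--1436.

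\bibitem{eot}
J. Ellenberg, R. Oberlin, T. Tao, \emph{The Kakeya set and maximal conjectures for algebraic varieties over finite fields}, Mathematika \textbf{56} (2010), 1--25.

\bibitem{hpvz}
Z. Hunter, C. Pohoata, J. Verstraete, S. Zhang, \emph{Large point-line matchings and small Nikodym sets}, arXiv:2601.19879.

\bibitem{oberlin}
R. Oberlin, \emph{Bounds for Kakeya-type maximal operators associated with $k$-planes}, Math. Res. Lett. \textbf{14} (2007), 87--97.

\bibitem{tao}
T. Tao, \emph{New Nikodym set constructions over finite fields}, arXiv:2511.07721.

\end{thebibliography}

\end{document}
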